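\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{vdef}{Definition}[section]
\newtheorem{lemma}[vdef]{Lemma}
\newtheorem{prop}[vdef]{Proposition}
\newtheorem{cor}[vdef]{Corollary}
\newtheorem{thm}[vdef]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[vdef]{Remark}
\newtheorem{exam}[vdef]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{step #1: #2.}}

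\title{Cohen--Macaulay Modules on Hypersurfaces:\\ Periodic Complexes and a Superpolynomial Rank Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rank of non-free maximal Cohen--Macaulay modules on a hypersurface whose singular locus has codimension $c$. Buchweitz, Greuel and Schreyer conjectured an exponential lower bound in $c$. We first estimate the endomorphisms of a periodic complex on a surface in terms of the rank of one differential. Next, using Frobenius powers and supernatural vector bundles, we turn this estimate into a lower bound for that rank in any dimension. Finally we deduce that every such module has rank at least $\exp(\sqrt c)/(100\,c^{9/4})$, in every characteristic and with no assumption on grading, genericity or stability. The same bound holds for non-split arithmetically Cohen--Macaulay bundles on smooth hypersurfaces in $\PP^c$. This rules out polynomial growth but does not reach the conjectured bound.
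\end{abstract}

\section{Introduction}

Matrix factorizations were introduced by Eisenbud \cite{Ei} to describe maximal Cohen--Macaulay modules over a hypersurface ring $R=Q/(f)$, with $Q$ regular local. Such a module is the cokernel of a square matrix $\varphi$ for which there is a matrix $\psi$ with $\varphi\psi=\psi\varphi=f\cdot\id$. Modulo $f$ the two matrices form a complex of period two.

In 1987 Buchweitz, Greuel and Schreyer \cite[Conjecture A]{BGS} conjectured that, for an algebraically closed residue field, a non-free maximal Cohen--Macaulay module has rank at least $2^{\lfloor (c-2)/2\rfloor}$. Here $c$ is the codimension of the singular locus in $\Spec R$. Their Conjecture B is the corresponding statement for vector bundles without intermediate cohomology on projective hypersurfaces. Spinor modules on quadrics attain the bound.

The conjecture is known for quadrics and simple singularities by work of Kn\"orrer \cite{Kn}. Ravindra and Tripathi \cite{RT} treated the first cases of small rank, and Erman \cite{Er} proved it for generic forms of fixed degree and strength. Ulrich modules, whose presentation matrices are linear, have been studied separately \cite{BES,LRT,K}. For arbitrary modules the best bound known to us is linear in $c$ and comes from the theory of determinantal ideals of Bruns \cite{Br}.

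\medskip

We prove that every non-free maximal Cohen--Macaulay module satisfies
\[
 \rk M\ \ge\ \frac{\exp(\sqrt c)}{100\,c^{9/4}} .
\]
Thus the minimal rank grows faster than every polynomial in $c$, uniformly over all hypersurfaces. We do not prove the conjecture itself, and our bound improves on the linear one only when $c$ is several hundred or more. The statement is about the rank of $M$, as in the conjecture. The size of the matrix $\varphi$ can be arbitrarily large compared with this rank, so the main task is to find estimates in which the size does not occur. We achieve this by reducing to surfaces, where it disappears from the leading term.

\medskip

Several ingredients come from earlier work. We test the complex against the supernatural bundles of Eisenbud and Schreyer \cite{ES}, in the spirit of the pairing of Eisenbud and Erman \cite{EE}. Asymptotic estimates along Frobenius powers go back to the intersection theorems \cite{Ro}, and were combined with Boij--S\"oderberg theory by Iyengar, Ma and Walker \cite{IMW}. The vanishing in Lemma~\ref{l:ghost} is a form of Kelly's lemma \cite{Ke}, used as in geometric proofs of the Brian\c con--Skoda theorem \cite{LT}. Chebyshev polynomials give the same square root in Littlewood-type problems \cite{BEK}.

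\medskip

The paper is organized as follows. Section 2 introduces periodic complexes and states the two results that we quote. Section 3 contains the estimate on surfaces. Section 4 proves the lower bound for periodic complexes over an arbitrary local ring. Section 5 applies it to modules and vector bundles on hypersurfaces.

\section{Basic notions}

Throughout, $(A,\m)$ is a Noetherian local ring of dimension $n$, and $\ell$ denotes length.

\subsection{Periodic complexes}

\begin{vdef}
A \emph{periodic complex} $C$ over $A$ consists of finitely generated free modules $V_0,V_1$ and maps
\[
 \varphi\colon V_1\to V_0,\qquad \psi\colon V_0\to V_1,\qquad \varphi\psi=0,\quad \psi\varphi=0 .
\]
It is \emph{minimal} if it is non-zero and all entries of $\varphi,\psi$ lie in $\m$. It is \emph{split on the punctured spectrum} if $C_\fp$ is contractible for every prime $\fp\ne\m$. The \emph{rank} of a matrix is the largest size of a non-zero minor.
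\end{vdef}

We regard $C$ as a $\mathbb Z/2$-graded complex and write $H(C)=H_0(C)\oplus H_1(C)$. The endomorphism complex is $\End C\cong C^*\otimes C$. An element $w\in A$ is \emph{null-homotopic on $C$} if $w\cdot\id$ is a boundary in $\End C$. It then kills the homology of $C\otimes X$, $C^*\otimes X$ and $\End C\otimes X$ for every module $X$.

Homology commutes with localization. Hence $C$ is split on the punctured spectrum if and only if the elements of some system of parameters are null-homotopic on $C$.

\begin{exam}\label{e:MF}
Let $R=Q/(f)$ be a hypersurface domain and $M\neq0$ a maximal Cohen--Macaulay module without free summand. By \cite[Section 6]{Ei} there is an exact minimal periodic complex over $R$ with $M\cong\coker\varphi\cong\im\psi$. Thus $\rk\psi=\rk M$. If $M$ is locally free on the punctured spectrum, then the complex is split there.
\end{exam}

\begin{rem}\label{r:basic}
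Let $n\ge2$ and let $C$ be minimal and split on the punctured spectrum. Then $V_0$ and $V_1$ have the same rank. Neither differential is zero: otherwise the determinant of the other one would vanish exactly at $\m$, against Krull's theorem.

If $A$ has characteristic $p$ and $q$ is a power of $p$, we write $C^{(q)}$ for the complex obtained by raising all entries to the $q$-th power. It is again minimal and split on the punctured spectrum. If $A$ is a domain, the ranks of its differentials are those of $C$.
\end{rem}

\subsection{Homology with coefficients}

Let $C$ be split on the punctured spectrum and put $E=\End C$. For a bounded complex $X$ of $A$-modules let $H(E\otimes X)$ be the homology of the $\mathbb Z/2$-graded total complex. Since $E$ has free terms, this is an $A$-linear homological functor on $D^b(A)$. If $X$ has finitely generated cohomology, then
\begin{equation}\label{e:sub}
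 \ell\, H(E\otimes X)\ \le\ \sum_i \ell\, H\big(E\otimes H^i(X)\big)\ <\ \infty .
\end{equation}
The identity of $C$ gives a natural map $H^0(X)\to H(E\otimes X)$, $\xi\mapsto[\id\otimes\xi]$.

\begin{lemma}\label{l:ghost}
Let $Y$ be a projective $A$-scheme whose closed fibre has dimension less than $n$. Let $\cV_n\to\dots\to\cV_0$ be maps of vector bundles, each inducing zero on the homology sheaves of the complexes $E\otimes\cV_i$. Then the composite
\[
 H\big(E\otimes R\Gamma(Y,\cV_n)\big)\to H\big(E\otimes R\Gamma(Y,\cV_0)\big)
\]
is zero.
\end{lemma}

\begin{proof}
Compute $R\Gamma$ with a finite affine cover and filter by \v Cech degree. The second page of the spectral sequence consists of the groups $H^j(Y,\mathcal H)$, where $\mathcal H$ is the homology sheaf. This sheaf is supported on the closed fibre, so only the columns $0\le j\le n-1$ are non-zero. Each map vanishes on the second page and therefore raises the filtration by one.
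\end{proof}

\subsection{Two known results}

We write $e(\fa)$ for the Hilbert--Samuel multiplicity of an $\m$-primary ideal.

\begin{thm}[Cutkosky {\cite[Theorem 6.5]{Cu}}]\label{t:vol}
Let $A$ be analytically unramified with $n>0$. Let $(\fa_j)_{j\ge1}$ be $\m$-primary ideals with $\fa_i\fa_j\subseteq\fa_{i+j}$. Then the limits
\[
 \lim_{j\to\infty}\frac{n!\,\ell(A/\fa_j)}{j^n}\qquad\text{and}\qquad \lim_{j\to\infty}\frac{e(\fa_j)}{j^n}
\]
exist and are equal.
\end{thm}

\begin{thm}[Hochster, see {\cite[Theorem 8.4.1]{BH}}]\label{t:Hochster}
Consider a finite system of polynomial equations over $\mathbb Z$ in unknowns $X_1,\dots,X_n,Y_1,\dots,Y_t$. Suppose it has a solution in a Noetherian local ring containing a field, in which $X_1,\dots,X_n$ is a system of parameters. Then it has such a solution in a Noetherian local ring of prime characteristic.
\end{thm}

\section{Periodic complexes on surfaces}

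In this section $A$ is a domain, $C$ is split on the punctured spectrum, and $r=\rk\psi$. We fix $f_1,f_2\in\m$, both null-homotopic on $C$, and put $\ff=(f_1,f_2)$. The dual $C^*$ satisfies the same assumptions, with $\varphi^*,\psi^*$ in the roles of $\varphi,\psi$.

\begin{vdef}
A finitely generated module $X$ is \emph{$\ff$-regular} if $f_1$ is injective on $X$, $f_2$ is injective on $X/f_1X$, and $w(X):=\ell(X/\ff X)$ is finite.
\end{vdef}

A non-zero $\ff$-regular module is Cohen--Macaulay of dimension two. Its multiplicity with respect to $\ff$ is $w(X)$, and $\ell(X/\ff^2X)=3w(X)$.

\begin{lemma}\label{l:kernel}
Let $X$ be $\ff$-regular and $L=\ker(\varphi\otimes X)$. Then
\begin{enumerate}
\item $L$ is $\ff$-regular and $w(L)=r\,w(X)$;
\item $\ff L\subseteq\im(\psi\otimes X)\subseteq L$;
\item $H_0(C\otimes X)$ is isomorphic to a submodule of $L/\ff L$.
\end{enumerate}
In particular both homology modules of $C\otimes X$ have length at most $r\,w(X)$.
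\end{lemma}

\begin{proof}
Put $B=\im(\varphi\otimes X)$ and $K=\ker(\psi\otimes X)$. Since $f_1$ is injective on $B$, the module $L/f_1L$ embeds in $V_1\otimes X/f_1X$. So $L$ is $\ff$-regular. At a non-maximal prime $C$ is split, whence $L_\fp\cong X_\fp^r$. The associativity formula for multiplicities gives $w(L)=r\,w(X)$.

The second claim says that $\ff$ kills $H_1(C\otimes X)$.

For the third we use Koszul homology $H_i(\ff;-)$. As $\ff$ kills $K/B$, we have $K/B=H_2(\ff;K/B)$. The connecting maps
\[
 H_2(\ff;K/B)\to H_1(\ff;B)\to H_0(\ff;L)=L/\ff L
\]
are injective, because $H_2(\ff;K)=0$ and $H_1(\ff;V_1\otimes X)=0$.
\end{proof}

For a finitely generated module $X$ put $\lambda(X)=\ell\,H(C^*\otimes X)$. In a short exact sequence, each of the three values of $\lambda$ is at most the sum of the other two. The Euler characteristic $\chi(X)$ of $C^*\otimes X$ is additive. It vanishes on modules of finite length, since $V_0$ and $V_1$ have the same rank.

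\begin{lemma}\label{l:lambda}
Let $X$ be $\ff$-regular and $\ff X\subseteq X'\subseteq X$. Then
\[
 \lambda(X)\le 2r\,w(X),\qquad \lambda(X')\le 7r\,w(X),\qquad \lambda(X'/\ff X)\le 14r\,w(X).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{l:kernel} for $C^*$ gives the first inequality, and also $|\chi(X)|\le r\,w(X)$.

Let $L'=\ker(\varphi^*\otimes X)$. Then $\ker(\varphi^*\otimes X')\subseteq L'$, and
\[
 \im(\psi^*\otimes X')\ \supseteq\ \ff\cdot\im(\psi^*\otimes X)\ \supseteq\ \ff^2L' .
\]
So one homology module of $C^*\otimes X'$ has length at most $3r\,w(X)$. Since $\chi(X')=\chi(X)$, the other has length at most $4r\,w(X)$.

The last inequality follows from the second, applied to $X'$ and to $\ff X$.
\end{proof}

\begin{prop}\label{p:surface}
If $X$ is $\ff$-regular, then $\ell\,H(\End C\otimes X)\le 23\,r^2\,w(X)$.
\end{prop}

\begin{proof}
Keep the notation $L,B,K$ from Lemma~\ref{l:kernel}. The complex $C\otimes X$ has the increasing filtration by subcomplexes
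\[
 L\ \subseteq\ (V_1\otimes X)\oplus B\ \subseteq\ (V_1\otimes X)\oplus K\ \subseteq\ C\otimes X .
\]
Its successive pieces are $L$, the cone of the identity of $B$, the module $H_0(C\otimes X)$, and $(V_0\otimes X)/K\cong\im(\psi\otimes X)$. The second piece is contractible and the others have zero differential.

Tensor this filtration with $C^*$. By Lemma~\ref{l:kernel} we may apply Lemma~\ref{l:lambda} to the $\ff$-regular module $L$. The three remaining pieces contribute at most $(2+14+7)\,r\,w(L)=23\,r^2w(X)$.
\end{proof}

Note that the ranks of $V_0$ and $V_1$ do not appear in this estimate.

\section{Computation of the lower bound}

Until Theorem~\ref{t:main}, $A$ is a complete local domain of characteristic $p>0$ and dimension $n\ge4$, with algebraically closed coefficient field $k$. The complex $C$ is minimal and split on the punctured spectrum. We put $r=\rk\psi$, $\rho=\rk\varphi$ and $E_q=\End C^{(q)}$, where $q$ runs over the powers of $p$.

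\subsection{The divisor of a periodic complex}

\begin{lemma}\label{l:divisor}
There are an integral scheme $Y_0$, projective over $A$ and isomorphic to $\Spec A$ over the punctured spectrum, and an effective Cartier divisor $\Gamma$ on $Y_0$, supported on the closed fibre, with the following properties.
\begin{enumerate}
\item $\cO(-\Gamma)\subseteq\m\cO_{Y_0}$.
\item Let $Y\to Y_0$ be birational with $Y$ integral, and let $\cO$ be a local ring of $Y$. An element of $\cO$ is null-homotopic on $C^{(q)}\otimes\cO$ if and only if it lies in the stalk of $\cO_Y(-q\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $I_j$ for the ideal of $j\times j$ minors. The ideals $I_j(\varphi)$ for $1\le j\le\rho$ and $I_j(\psi)$ for $1\le j\le r$ are $\m$-primary. So is
\[
 J=I_\rho(\varphi)I_{r-1}(\psi)+I_{\rho-1}(\varphi)I_r(\psi).
\]
Let $Y_0$ be the blow-up of the product of all these ideals.

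A matrix over a local domain whose ideals of minors are all principal can be diagonalized, with each diagonal entry dividing the next. Indeed, one entry divides all others, so one can clear its row and column and continue by induction. Over a local ring $\cO$ of $Y_0$ it follows that $\ker\varphi$ and $\ker\psi$ are free direct summands. Choose complements to them and diagonalize. Then $C\otimes\cO$ is a direct sum of complexes $\cO\rightleftarrows\cO$ in which one map is zero. The other maps are non-zero elements $a_1\mid\dots\mid a_\rho$, coming from $\varphi$, and $b_1\mid\dots\mid b_r$, coming from $\psi$.

An element is null-homotopic on this sum if and only if it lies in $(a_\rho)\cap(b_r)$. Since $J\cO$ is principal, so is $(a_\rho,b_r)$, and one of $a_\rho,b_r$ divides the other. Hence
\[
 \cO(-\Gamma):=I_\rho(\varphi)I_{\rho-1}(\varphi)^{-1}\ \cap\ I_r(\psi)I_{r-1}(\psi)^{-1}
\]
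is an invertible ideal of $\cO_{Y_0}$, contained in $I_1(\varphi)\cO_{Y_0}\subseteq\m\cO_{Y_0}$. The decomposition is preserved by pull-back to $Y$ and by raising entries to the $q$-th power, which proves the second property.
\end{proof}

\begin{cor}\label{c:loss}
Let $Y\to Y_0$ be projective and birational with $Y$ integral. Let $\cV$ be a vector bundle on $Y$ and $D$ an effective Cartier divisor with $\cO(-D)\subseteq\cO(-q\Gamma)$. Then the map
\[
 H\big(E_q\otimes R\Gamma(Y,\cV(-nD))\big)\to H\big(E_q\otimes R\Gamma(Y,\cV)\big)
\]
is zero.
\end{cor}

\begin{proof}
Each inclusion $\cV(-(i+1)D)\to\cV(-iD)$ is locally multiplication by a null-homotopic element. Apply Lemma~\ref{l:ghost}.
\end{proof}

Define ideals $\fa_j=A\cap H^0(Y_0,\cO(-j\Gamma))$. They are $\m$-primary and satisfy $\fa_i\fa_j\subseteq\fa_{i+j}$.

\begin{cor}\label{c:global}
There is a constant $c_0$ such that $w^{nq+c_0}$ is null-homotopic on $C^{(q)}$ for all $w\in\fa_1$ and all $q$.
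\end{cor}

\begin{proof}
The cone $Z$ of $A\to R\Gamma(Y_0,\cO)$ has cohomology of finite length, so some power $\m^{c_0}$ acts as zero on $Z$ in $D^b(A)$. We may assume $w\neq0$. By Corollary~\ref{c:loss}, with $D$ the divisor of $w^q$, the class $w^{nq}[\id]\in H(E_q)$ vanishes in $H(E_q\otimes R\Gamma(Y_0,\cO))$. It therefore comes from $H(E_q\otimes Z)$, and is killed by $w^{c_0}$.
\end{proof}

\subsection{Choice of parameters}\label{s:param}

Let $v$ be the common limit of Theorem~\ref{t:vol} for the family $(\fa_j)$. By Lemma~\ref{l:divisor}, $\fa_j$ lies in the integral closure of $\m^j$. Hence $v\ge e(\m)>0$.

Fix $\eta>0$ and choose a power $a$ of $p$ with $e(\fa_a)\le(1+\eta)v\,a^n$. Replace $(C,\Gamma)$ by $(C^{(a)},a\Gamma)$. This preserves $r$ and the conclusions of Lemma~\ref{l:divisor}, and it replaces $\fa_j$ by $\fa_{aj}$ and $v$ by $va^n$. So from now on
\[
 \mu:=e(\fa_1)\le(1+\eta)v .
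\]

Put $m=n-2$ and choose a minimal reduction $x_1,\dots,x_m,y_1,y_2$ of $\fa_1$. Then $A$ is a finite module of rank $\mu$ over $S=k[[x_1,\dots,x_m,y_1,y_2]]$. Let $\n$ be the maximal ideal of $S$. We have $\n^jA\subseteq\fa_j$, and $\mu-v\le\eta\mu$ gives
\begin{equation}\label{e:close}
 \ell(\fa_j/\n^jA)\ \le\ \big(\eta\mu+o(1)\big)\,j^n/n!\qquad(j\to\infty).
\end{equation}

The $S$-module $A$ becomes free after inverting a non-zero power series. After a general $k$-linear change of the parameters, this series does not lie in the prime $(x_1,\dots,x_m)S$. We may thus assume that $A$ is free at that prime.

In what follows, constants and error terms may depend on all these choices, but not on $q$. Let $T=k[x_1,\dots,x_m]$, and for $G\in D^b(T)$ put
\[
 \bH_q(G)=H\big(E_q\otimes_A(A\otimes_T^{\mathbf L}G)\big).
\]

\begin{prop}\label{p:point}
We have $\ell\,\bH_q(k)\le 23\,n^2r^2\mu\,q^2+O(q)$.
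\end{prop}

\begin{proof}
The complex $A\otimes^{\mathbf L}_Tk$ is the Koszul complex on $x_1,\dots,x_m$. Its homology modules are finite over $S_0=k[[y_1,y_2]]$. By the freeness assumption, the higher ones are torsion and the zeroth one has rank $\mu$.

Let $X$ be the double $S_0$-dual of the zeroth one. It is an $A$-module and is free of rank $\mu$ over $S_0$. The map to the double dual has kernel and cokernel of dimension at most one.

Put $f_i=y_i^{nq+c_0}$. These elements are null-homotopic on $C^{(q)}$ by Corollary~\ref{c:global}, and $w(X)=\mu(nq+c_0)^2$. Proposition~\ref{p:surface} gives
\[
 \ell\,H(E_q\otimes X)\le 23\,r^2\mu\,(nq+c_0)^2 .
\]

By \eqref{e:sub}, it remains to prove $\ell\,H(E_q\otimes A/\fp)=O(q)$ for a prime $\fp\supseteq(x_1,\dots,x_m)$ with $\dim A/\fp\le1$. The rank of the free module $E_q$ does not depend on $q$, which settles $\fp=\m$. Otherwise some $y_i$ is not in $\fp$. As $f_i$ kills $H(E_q\otimes A/\fp)$, this module embeds in $H(E_q\otimes A/(\fp,f_i))$. The latter has length $O(q)$.
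\end{proof}

\subsection{The test complex}

Fix real numbers $\alpha_1,\dots,\alpha_{m-1}\in[0,n]$ and put $u(t)=\prod_i(t+\alpha_i)$. Let $\PP=\operatorname{Proj}T$. Multiplication of binary linear forms defines a finite flat morphism
\[
 \pi\colon(\PP^1)^{m-1}\to\PP,\qquad \pi^*\cO(1)=\cO(1,\dots,1),
\]
of degree $b=(m-1)!$. Following \cite{ES}, we consider the vector bundle
\[
 \cE=\pi_*\cO(a_1,\dots,a_{m-1}),\qquad a_i=\lfloor\alpha_iq\rfloor .
\]
The K\"unneth formula gives
\begin{equation}\label{e:Kunneth}
 \sum_j\dim H^j(\PP,\cE(l))=\prod_i|l+a_i+1| ,
\end{equation}
and for $l\ge0$ only $H^0$ is non-zero.

Let $\widetilde{\mathbb A}\subseteq\PP\times\Spec T$ be the blow-up of the origin. It is the relative spectrum of $\bigoplus_{l\ge0}\cO(l)$ over $\PP$. For $j\in\mathbb Z$ put
\[
 G_j=R\Gamma\big(\widetilde{\mathbb A},\cE(j)\big)=\bigoplus_{l\ge j}R\Gamma(\PP,\cE(l))\ \in D^b(T).
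\]
The inclusion $G_{j+1}\to G_j$ is induced by the ideal $\cO(1)$ of the exceptional divisor. The complex $G_0$ is quasi-isomorphic to the graded module $N=\bigoplus_{l\ge0}H^0(\cE(l))$.

Let $Y$ be the blow-up of $Y_0$ along $(x_1,\dots,x_m)$. It maps to $\widetilde{\mathbb A}$. If $g\colon Y\to\PP$ is the induced morphism, then
\[
 g^*\cO(1)=(x_1,\dots,x_m)\cO_Y=:\cO(-\Delta)\ \subseteq\ \cO(-\Gamma).
\]
Pull-back gives maps $\theta_j\colon A\otimes^{\mathbf L}_TG_j\to R\Gamma(Y,g^*\cE(j))$, compatible with the inclusions.

\begin{lemma}\label{l:z}
There is a non-zero $z\in A$, independent of $q$, which kills the image of $\bH_q(G_0)\to\bH_q(G_{-nq})$.
\end{lemma}

\begin{proof}
Let $h\colon Y\to\PP_A=\PP\times\Spec A$ be the natural map. By the projection formula, every $\theta_j$ is obtained from the single morphism
\[
 \theta\colon\ \cO_{\widetilde{\mathbb A}}\otimes^{\mathbf L}_TA\longrightarrow Rh_*\cO_Y
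\]
in $D^b(\operatorname{coh}\PP_A)$, by tensoring with $\cE(j)$ and applying $R\Gamma$.

After inverting $x_1$, both blow-ups are isomorphisms and so is $\theta$. Hence some power $z$ of $x_1$ acts as zero on the cone of $\theta$. Consequently $z$ kills the kernel of
\[
 \bH_q(G_j)\to H\big(E_q\otimes R\Gamma(Y,g^*\cE(j))\big)
\]
for all $j$ and $q$. By Corollary~\ref{c:loss} with $D=q\Delta$, the image of $\bH_q(G_0)$ in $\bH_q(G_{-nq})$ lies in this kernel.
\end{proof}

We now estimate the length of $z\,\bH_q(G_0)$ from both sides.

\begin{prop}\label{p:upper}
We have
\[
 \ell\big(z\,\bH_q(G_0)\big)\ \le\ \Big(23\,n^2r^2\mu\int_{-n}^0|u(t)|\,dt+o(1)\Big)\,q^n .
\]
\end{prop}

\begin{proof}
Let $W$ be the cone of $G_0\to G_{-nq}$. By Lemma~\ref{l:z}, the module $z\,\bH_q(G_0)$ lies in the image of the connecting map from $\bH_q(W)$.

The cohomology of $W$ is the graded $T$-module $\bigoplus_{-nq\le l<0}H^*(\cE(l))$. By \eqref{e:Kunneth} its dimension is
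\[
 \Big(\int_{-n}^0|u(t)|\,dt+o(1)\Big)q^m .
\]
Filtering it by copies of $k$, we see that $\ell\,\bH_q(W)$ is at most this number times $\ell\,\bH_q(k)$. Now apply Proposition~\ref{p:point} and recall that $m+2=n$.
\end{proof}

\begin{prop}\label{p:lower}
We have
\[
 \ell\big(z\,\bH_q(G_0)\big)\ \ge\ \Big(\frac\mu2\int_0^1u(t)(1-t)^2\,dt-\eta\,\mu\,\frac{b\,(n+1)^n}{n!}-o(1)\Big)\,q^n .
\]
\end{prop}

\begin{proof}
The identity of $C^{(q)}$ gives an $A$-linear map
\[
 \iota\colon A\otimes_TN=H^0(A\otimes_T^{\mathbf L}G_0)\to\bH_q(G_0).
\]
We exhibit a large subspace of $z(A\otimes_TN)$ on which $\iota$ has a small kernel.

\step{1}{embedding the bundle}
Choose an injection $\pi_*\cO\to\cO(c_1)^b$ on $\PP$, with $c_1\ge0$ independent of $q$. Since $a_i\le nq$, the line bundle $\cO(a_1,\dots,a_{m-1})$ embeds in $\pi^*\cO(nq)$. We obtain an injection $\cE\to\cO(d)^b$ with $d=nq+c_1$. It induces an injective $T$-linear map $\sigma\colon N\to T^b$ that raises degrees by $d$. We also write $\sigma$ for the $A$-linear extension $A\otimes_TN\to A^b$.

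\step{2}{the kernel of $\iota$}
Let $\xi\in\ker\iota$, and let $s$ be its image in $H^0(Y,g^*\cE)$. By naturality, $\id\otimes s$ is a boundary in $E_q\otimes g^*\cE$ on every affine open subset of $Y$. In a local frame of $g^*\cE$, each coordinate of $s$ is therefore null-homotopic on $C^{(q)}$. By Lemma~\ref{l:divisor}, $s$ is a section of $(g^*\cE)(-q\Gamma)$.

The map $g^*\cE\to\cO(-d\Delta)^b$ sends $s$ to $\sigma(\xi)$. As $\cO(-\Delta)\subseteq\cO(-\Gamma)$, we conclude that
\begin{equation}\label{e:ker}
 \sigma(\ker\iota)\subseteq(\fa_{d+q})^{\oplus b}.
\end{equation}

\step{3}{a large subspace}
Choose $w_1,\dots,w_\mu\in A$ linearly independent over $S$. Since $A$ is a domain, $F=\sum_i S\,zw_i$ is free of rank $\mu$. By the Artin--Rees lemma there is a constant $c_2$ with $F\cap\n^jA\subseteq\n^{j-c_2}F$ for all $j\ge c_2$.

Let $U$ be the part of degree less than $q-c_2$ in the graded vector space $N\otimes_kk[y_1,y_2]$. Consider the $k$-linear map
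\[
 \kappa\colon U^\mu\to z(A\otimes_TN),\qquad(\nu_i)\mapsto\sum_i zw_i\,\nu_i .
\]
We have $\sigma\kappa(\nu)=\sum_i zw_i\,\sigma(\nu_i)$, and the entries of $\sigma(\nu_i)$ are polynomials of degree less than $d+q-c_2$. Suppose that $\sigma\kappa(\nu)$ has all entries in $\n^{d+q}A$. Then all these polynomials lie in $\n^{d+q-c_2}$, so they vanish and $\nu=0$. Thus $\sigma\kappa$ embeds $U^\mu$ in $(A/\n^{d+q}A)^{\oplus b}$.

\step{4}{counting}
By \eqref{e:ker} and step 3, the kernel of $\iota\kappa$ embeds in $(\fa_{d+q}/\n^{d+q}A)^{\oplus b}$. Hence
\[
 \ell\big(z\,\bH_q(G_0)\big)\ \ge\ \mu\dim U-b\,\ell(\fa_{d+q}/\n^{d+q}A).
\]
The last term is bounded by \eqref{e:close}, with $d+q=(n+1)q+c_1$. Finally, \eqref{e:Kunneth} gives
\[
 \dim U=\sum_{0\le l<q-c_2}\binom{q-c_2-l+1}{2}\prod_i(l+a_i+1)
 =\Big(\frac12\int_0^1u(t)(1-t)^2\,dt+o(1)\Big)q^n . \qedhere
\]
\end{proof}

\begin{cor}\label{c:ineq}
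Let $u$ be a real polynomial of degree $n-3$ with positive leading coefficient and all roots in $[-n,0]$. Then
\begin{equation}\label{e:ineq}
 \int_0^1u(t)(1-t)^2\,dt\ \le\ 46\,n^2r^2\int_{-n}^0|u(t)|\,dt .
\end{equation}
\end{cor}

\begin{proof}
We may take $u$ monic. Compare Propositions~\ref{p:upper} and \ref{p:lower}, divide by $\mu q^n/2$, and let $q\to\infty$. This gives \eqref{e:ineq} up to the error $2\eta\,b\,(n+1)^n/n!$. The resulting inequality involves only $u,n,r$ and $\eta$, and $\eta>0$ was arbitrary.
\end{proof}

\subsection{The bound for periodic complexes}

We now drop the assumptions made at the beginning of this section. Put
\[
 \beta(n)=\frac{\exp(\sqrt n)}{100\,n^{9/4}} .
\]
One checks that $\beta(n)<1$ for $1\le n\le41$, and that $\beta$ is increasing for $n\ge21$.

\begin{thm}\label{t:main}
Let $A$ be a Noetherian local ring of dimension $n\ge2$. Let $C=(\varphi,\psi)$ be a minimal periodic complex over $A$ that is split on the punctured spectrum. Then both $\varphi$ and $\psi$ have rank at least $\beta(n)$.
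\end{thm}

\begin{proof}
By symmetry it suffices to treat $r=\rk\psi$. By Remark~\ref{r:basic} we have $r\ge1$, so we may assume $n\ge42$. We first prove
\begin{equation}\label{e:75}
 r\ \ge\ \frac{\exp(\sqrt n)}{75\,n^{9/4}}\qquad\text{if $A$ contains a field and $n\ge41$.}
\end{equation}

\step{1}{complete domains of characteristic $p$}
Let $A$ be as in Corollary~\ref{c:ineq}. Take $u(t)=\mathsf T_{n-3}(1+2t/n)$, where $\mathsf T_{n-3}$ is the Chebyshev polynomial of the first kind. Its roots lie in $[-n,0]$, and $|u|\le1$ there. For $0\le t\le1$ we have
\[
 u(t)=\cosh\Big(2(n-3)\arsinh\sqrt{t/n}\Big).
\]
Using $\arsinh x\ge x-x^3/6$, the argument of $\cosh$ is at least
\[
 2\Big(n-\frac{19}{6}\Big)\sqrt{t/n}\ \ge\ 2\sqrt{nt}-1 .
\]
Therefore $u(t)\ge\frac12\exp(2\sqrt n-3)$ for $1-n^{-1/2}\le t\le1$. Now \eqref{e:ineq} gives
\[
 \frac{\exp(2\sqrt n-3)}{6\,n^{3/2}}\ \le\ 46\,n^3r^2 .
\]
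Since $276\exp(3)<75^2$, this is \eqref{e:75}.

\step{2}{arbitrary rings of characteristic $p$}
There is a flat local extension of $A$ of the same dimension that is complete and has algebraically closed residue field. Divide it by a minimal prime of maximal dimension. After this base change $C$ is still minimal, a system of parameters is still null-homotopic, and the rank of $\psi$ has not increased. So step 1 applies.

\step{3}{rings containing $\mathbb Q$}
Choose a system of parameters $X_1,\dots,X_n$ that is null-homotopic on $C$. The following conditions form a finite system of polynomial equations over $\mathbb Z$, in the $X_i$, the matrix entries, and auxiliary unknowns:
\begin{itemize}
\item $\varphi\psi=0$ and $\psi\varphi=0$;
\item all minors of $\psi$ of size $r+1$ vanish;
\item each $X_i$ is null-homotopic;
\item a fixed power of each entry of $\varphi$ and $\psi$ lies in $(X_1,\dots,X_n)$.
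\end{itemize}
By Theorem~\ref{t:Hochster} the system has a solution in an $n$-dimensional local ring of prime characteristic, with the $X_i$ a system of parameters. This solution is a minimal periodic complex, split on the punctured spectrum, with $\rk\psi\le r$. So step 2 applies, and \eqref{e:75} is proved. In particular $r\ge\beta(n)$ whenever $A$ contains a field.

\step{4}{the remaining rings}
If $A$ contains no field, its residue field has characteristic $p>0$. The ring $A/pA$ contains a field and has dimension $n$ or $n-1$. Apply \eqref{e:75} to $C/pC$. Since $\exp(\sqrt n-\sqrt{n-1})<4/3$ for $n\ge42$, we obtain $r\ge\beta(n)$.
\end{proof}

\section{Modules and bundles on hypersurfaces}

\begin{cor}\label{c:BGS}
Let $Q$ be a regular local ring, and let $R=Q/(f)$ be a hypersurface whose singular locus has codimension $c\ge2$ in $\Spec R$. Then every non-free maximal Cohen--Macaulay $R$-module $M$ satisfies
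\[
 \rk M\ \ge\ \frac{\exp(\sqrt c)}{100\,c^{9/4}} .
\]
\end{cor}

\begin{proof}
By Serre's criterion $R$ is a normal domain. Let $\fp$ be a minimal prime of the non-free locus of $M$. A maximal Cohen--Macaulay module over a regular local ring is free, so $n=\dim R_\fp\ge c$.

Write $M_\fp$ as the sum of a free module and a module $M'\neq0$ without free summand. Then $M'$ is maximal Cohen--Macaulay over the hypersurface $R_\fp$ and locally free on its punctured spectrum. Example~\ref{e:MF} and Theorem~\ref{t:main} give
\[
 \rk M\ \ge\ \rk M'\ \ge\ \max\{1,\beta(n)\}\ \ge\ \beta(c). \qedhere
\]
\end{proof}

\begin{cor}\label{c:ACM}
Let $X\subset\PP^n$ be a smooth hypersurface over a field, with $n\ge3$. Let $\mathcal F$ be a vector bundle on $X$ with $H^i(X,\mathcal F(j))=0$ for all $0<i<n-1$ and all $j$. If
\[
 \rk\mathcal F<\frac{\exp(\sqrt n)}{100\,n^{9/4}},
\]
then $\mathcal F$ is a direct sum of line bundles $\cO_X(j)$.
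\end{cor}

\begin{proof}
The module $\bigoplus_jH^0(X,\mathcal F(j))$ is graded maximal Cohen--Macaulay over the homogeneous coordinate ring of $X$. This ring has dimension $n$ and is regular away from the vertex. By Corollary~\ref{c:BGS} the module is free at the vertex, hence graded free.
\end{proof}

\begin{rem}
Theorem~\ref{t:main} does not require a hypersurface. Let $R$ be any local domain of dimension $n\ge2$ and $M\ne0$ a module that is locally free on the punctured spectrum. If $M$ is isomorphic to its second syzygy in a minimal free resolution, then $\rk M\ge\beta(n)$.
\end{rem}

\begin{rem}
The gap between Corollary~\ref{c:BGS} and the conjecture cannot be closed by a better choice of $u$ in \eqref{e:ineq}. Among polynomials of a given degree that are bounded by $1$ on $[-n,0]$, the Chebyshev polynomial grows fastest outside that interval. Moreover, the supremum norm and the $L^1$ norm of $u$ on the interval differ by at most a factor polynomial in $n$. So \eqref{e:ineq} yields no more than $\exp(\sqrt n)$ up to such a factor, and an exponential bound will need a further idea.
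\end{rem}

\end{document}
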